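\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\Bclose}{\overline{\mathcal{B}}}
\newcommand{\hb}{\partial_h\Teich(S)}
\newcommand{\eps}{\varepsilon}
\newcommand{\I}{\mathrm{i}}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Teichm\"uller horoboundary has quadratic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
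We determine all the horofunctions of the Teichm\"uller metric. For a Teichm\"uller space of complex dimension $k\geq 2$, we deduce that the closure of the set of Busemann points has dimension $k^2/2+O(k)$, whereas every non-empty open subset of the horoboundary has the strictly larger dimension $k^2+O(k)$. In particular, the horofunction compactification is not a closed ball.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{horofunction} of a proper metric space is a locally uniform limit, up to additive constants, of distance functions to points that escape to infinity. The horofunctions form the \emph{horoboundary}, and adding it to the space gives the \emph{horofunction compactification} \cite{Gromov}. The horofunctions reached along almost-geodesic rays are called \emph{Busemann points} \cite{Rieffel}.

Let $S$ be a surface of genus $g$ with $p$ punctures. Throughout the paper,
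\[
k:=3g+p-3\geq 2
\]
is the complex dimension of its Teichm\"uller space $\Teich(S)$. For the Thurston metric, the horofunction compactification of $\Teich(S)$ is Thurston's closed ball \cite{WalshThurston}. For the Teichm\"uller metric, Liu and Su \cite{LiuSu} identified it with the Gardiner--Masur compactification \cite{GM}. A point of the horoboundary $\hb$ is thus the projective class of a function on the space $\MF(S)$ of measured foliations, obtained as a rescaled limit of square roots of extremal length.

Walsh \cite{Walsh} computed the set $\mathcal B$ of Busemann points in these terms. Miyachi \cite{Miyachi} showed that there are other horofunctions, and explicit ones were obtained as limits of Dehn multitwists by Fortier Bourque \cite{FB} and of more general mapping classes by Liu and Shi \cite{LiuShi}. Azemar \cite{Azemar} proved that $\mathcal B$ is not dense in $\hb$, and then Azemar and Fortier Bourque \cite{AFB} proved that it is nowhere dense. We show that its closure $\Bclose$ has only about half the dimension of any open set.

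\begin{thm}\label{thm:dim}
The topological dimension of the closure of the set of Busemann points satisfies
\[
\frac{k(k+1)}2-1\leq \dim \Bclose\leq \frac{k(k+1)}2+k-1,
\]
while every non-empty open set $U\subset\hb$ satisfies
\[
k^2+k-1\leq \dim U\leq k^2+8k-1 .
\]
\end{thm}

Hence $\dim U-\dim\Bclose\geq k(k-1)/2\geq1$. This implies the theorem of \cite{AFB}, which says that $U\not\subset\Bclose$. The leading terms are sharp, but we do not determine the linear terms. Since $k^2+k-1>2k$, we also rule out a possibility left open in the introduction of \cite{AFB}.

\begin{cor}\label{cor:ball}
The horofunction compactification of the Teichm\"uller metric is not homeomorphic to a closed ball. In fact, it is not a manifold with boundary near any point of $\hb$.
\end{cor}

These results come from a formula for all horofunctions. Let $\calP\subset\MF(S)^k$ be the closure of the set of tuples $(w_1\gamma_1,\ldots,w_k\gamma_k)$, where the curves $\gamma_j$ form a pants decomposition and $w_j>0$. A \emph{noded surface} $Y$ consists of a possibly empty multicurve $\sigma=\sigma_{r+1}\cup\dots\cup\sigma_k$, whose components are the \emph{nodes}, and a conformal structure of finite type on $S\setminus\sigma$.

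\begin{thm}\label{thm:all}
A non-zero function $\xi:\MF(S)\to\RR_{\geq0}$ represents a point of $\hb$ if and only if
\begin{equation}\label{eq:main}
\xi(F)^2=\EL\Big(\sum_{j\leq r} i(A_j,F)\,K_j,\;Y\Big)+\sum_{j>r} i(A_j,F)^2
\end{equation}
for some $0\le r\le k$, some noded surface $Y$ with $k-r$ nodes, some $(A_1,\ldots,A_k)\in\calP$, and some $K_1,\ldots,K_r$ whose non-zero terms are the indecomposable components of a measured foliation on $Y$. Moreover:
\begin{enumerate}
\item $\Bclose$ is the set of points that can be represented in this way with $r=0$;
\item the limits of Dehn multitwists \eqref{eq:twistlimit} are dense in $\hb$.
\end{enumerate}
\end{thm}

The set $\calP$ depends only on the topology of $S$. If $k=2$, it consists of all pairs with $i(A_1,A_2)=0$. The analogous statement is false for large $k$ (Proposition~\ref{prop:notall}).

The closest earlier result is due to Liu and Shi \cite{LiuShi}. They proved that a projective limit of distinct mapping classes acts on $\MF(S)$ as $\sum_j i(A_j,\cdot)K_j$ for two families of disjoint foliations, and used this to describe the accumulation points of an orbit in $\hb$. That corresponds to the necessity of \eqref{eq:main} in the case without nodes, and without the condition $(A_j)\in\calP$, which is what allows for a converse. Part (1) sharpens Azemar's result that the squares of points of $\Bclose$ are quadratic polynomials in intersection numbers \cite[Proposition 6.2]{Azemar}.

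Section~\ref{sec:defs} collects the known results that we use. Section~\ref{sec:pants} studies $\calP$, and Section~\ref{sec:noded} gives an asymptotic formula for extremal length near a noded surface. The two are combined in Section~\ref{sec:all} to prove Theorem~\ref{thm:all}. Section~\ref{sec:notall}, which is not needed afterwards, constructs disjoint foliations that do not form a point of $\calP$. The upper and lower bounds of Theorem~\ref{thm:dim} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}.

\section{Definitions and notation}\label{sec:defs}

\subsection{Measured foliations}

See \cite{FLP,PH} for background. A \emph{curve} is an essential, non-peripheral simple closed curve, and $\MF(S)$ includes $0$. Two foliations are \emph{disjoint} if their intersection number vanishes. Disjoint foliations can be added, and intersection numbers are then additive. Every foliation is the sum of its \emph{indecomposable components}, which are weighted curves and ergodic measures on minimal components. A family of pairwise disjoint, non-proportional indecomposable foliations has at most $k$ elements.

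\begin{lem}[{\cite[Lemma 6.3 of the arXiv version]{Walsh}}]\label{lem:isolate}
If $G_0,\ldots,G_s$ is such a family and $\eps>0$, then there is a curve $\alpha$ with $i(G_l,\alpha)<\eps\, i(G_0,\alpha)$ for all $l\geq1$.
\end{lem}

\subsection{Extremal length}

Let $Q(X)$ be the space of integrable holomorphic quadratic differentials on $X$, and let $Q^1(X)$ be its unit sphere. The vertical foliation $V(q)$ has transverse measure $|\re\sqrt q|$, and $H(q)=V(-q)$. The map $V:Q(X)\to\MF(S)$ is a homeomorphism \cite{HM}, and extremal length is defined by $\EL(V(q),X)=\|q\|$. It satisfies Minsky's inequality
\[
i(F,G)^2\leq\EL(F,X)\EL(G,X).
\]
For $F,G\neq0$, equality holds exactly when $F$ and $G$ are multiples of $V(q)$ and $H(q)$ for some $q\in Q(X)$ \cite{GM}. In particular,
\begin{equation}\label{eq:dual}
\EL(F,X)^{1/2}=\sup\{i(F,G):\EL(G,X)\leq1\}.
\end{equation}
By Kerckhoff's formula \cite{Kerckhoff}, the Teichm\"uller distance is given by $e^{2d(X,X')}=\sup_F\EL(F,X)/\EL(F,X')$.

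Let $R_q(t)$ be the Teichm\"uller geodesic defined by $q\in Q^1(X)$, and let $G_l$ be the indecomposable components of $V(q)$. By \cite[Theorem 1]{Walsh} and \cite[Lemma 4.7]{AFB} respectively,
\begin{gather}
\lim_{t\to\infty}e^{-2t}\EL(F,R_q(t))=\calE_q(F)^2:=\sum_l\frac{i(G_l,F)^2}{i(G_l,H(q))},\label{eq:walsh}\\
\lim_{t\to\infty}e^{2t}\EL(G_l,R_q(t))=i(G_l,H(q)).\label{eq:pinch}
\end{gather}

\subsection{The horoboundary}

Fix a basepoint $o\in\Teich(S)$. The map $X\mapsto e^{-d(o,X)}\EL(\cdot,X)^{1/2}$ extends to an embedding of the horofunction compactification in the space of continuous functions on $\MF(S)$, with the topology of locally uniform convergence \cite{LiuSu,Walsh}. We identify a point of $\hb$ with its image, and say that the positive multiples of this function \emph{represent} it. If representatives converge pointwise to a non-zero function, then that function represents the limit of the corresponding points.

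The Busemann points are the functions $\calE_q$ with $q\in Q^1(o)$ \cite{Walsh}. There is a continuous map $\Pi:\hb\to Q^1(o)$ such that $q_n\to\Pi(\xi)$ whenever $q_n\in Q^1(o)$, $t_n\to\infty$ and $R_{q_n}(t_n)\to\xi$ \cite[Theorem 1.1]{Azemar}.

Let $\gamma_1,\ldots,\gamma_k$ be a pants decomposition, let $\tau_j$ be the Dehn twist about $\gamma_j$, let $w_j\geq0$, and let $\phi_n=\prod_j\tau_j^{\lfloor nw_j\rfloor}$. Then $\phi_n(F)/n\to\sum_jw_ji(\gamma_j,F)\gamma_j$. For positive weights, $\phi_n(X)$ converges to the point represented by
\begin{equation}\label{eq:twistlimit}
F\mapsto\EL\Big(\sum_jw_j\,i(\gamma_j,F)\gamma_j,\;X\Big)^{1/2},
\end{equation}
see \cite[Corollary 3.4]{FB} and \cite[Lemma 3.2]{AFB}.

\subsection{Noded surfaces}

Let $Y$ be a noded surface with nodes $\sigma_j$, $r<j\leq k$. Foliations and quadratic differentials on $Y$ are defined component by component, and intersection numbers and extremal lengths are summed over components. A foliation on $Y$ has at most $r$ indecomposable components.

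Fix holomorphic coordinates $z_j,z_j'$ at the two punctures corresponding to $\sigma_j$, which map disjoint neighborhoods onto the disk of radius $2$. For small $u_j\neq0$, we \emph{plumb} $Y$ by removing the two unit disks and inserting the annulus $C_j=\{|u_j|\leq|z_j|\leq1\}$, with $z_jz_j'=u_j$. In the coordinate $\zeta$ given by $z_j=e^{2\pi\I\zeta}$, this annulus is the cylinder $(\RR/\mathbb Z)\times[0,M_j]$, where $M_j$ is its modulus. We mark the result so that the marking twists at most once across each $C_j$.

A sequence $Y_n\in\Teich(S)$ \emph{degenerates} to $Y$ if it is obtained by plumbing, with all moduli $M_j=M_j(n)$ tending to infinity, from conformal structures that converge smoothly to $Y$ and agree with it on the coordinate disks and near the punctures. By compactness of the Deligne--Mumford compactification, every sequence in $\Teich(S)$ has a subsequence of the form $\phi_n(Y_n)$, where $\phi_n\in\MCG(S)$ and $Y_n$ degenerates to a noded surface, possibly without nodes \cite{Masur,HK}.

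\subsection{Dimension}

We use the following properties of the topological dimension of separable metric spaces \cite{HW}. It is monotone under inclusion, it is at most the Hausdorff dimension, and $\dim(U\times\RR)\leq\dim U+1$. If $f:Z\to Z'$ is a continuous map between compact spaces, then Hurewicz's theorem states that $\dim Z\leq\dim Z'+\sup_z\dim f^{-1}(z)$.

\section{Limits of pants decompositions}\label{sec:pants}

The entries of a point of $\calP$ are pairwise disjoint. The set $\calP$ is invariant under permuting the entries and under multiplying them by non-negative numbers. Our first lemma is a version of \cite[Proposition 5.3]{AFB} that keeps track of the order of the curves, and its first step is taken from there.

Two curves of a pants decomposition are \emph{adjacent} if they bound a common pair of pants. The resulting adjacency graph is connected.

\begin{lem}\label{lem:orbit}
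For every ordered pants decomposition $\gamma$, the tuples $(w_jf(\gamma_j))_j$ with $w_j>0$ and $f\in\MCG(S)$ are dense in $\calP$.
\end{lem}
\begin{proof}
Let $\calP_\gamma$ be their closure. Suppose that a pants decomposition $\delta$ differs from $\gamma$ only in the entry $j$. Twisting about $\delta_j$ and rescaling that entry shows that every weighting of $\delta$ is in $\calP_\gamma$. Hence $\calP_\delta\subset\calP_\gamma$, and equality holds by symmetry. Since the pants graph is connected \cite{HT}, it remains to show that such moves can transpose two adjacent curves $\alpha_1,\alpha_2$.

These curves lie in a five-holed sphere or a two-holed torus in the complement of the others. The curve graphs of these two surfaces are isomorphic \cite{Luo}, and each edge lies in a pentagon $\alpha_1,\ldots,\alpha_5$. The required moves are
\[
(\alpha_1,\alpha_2)\to(\alpha_3,\alpha_2)\to(\alpha_3,\alpha_4)\to(\alpha_5,\alpha_4)\to(\alpha_5,\alpha_1)\to(\alpha_2,\alpha_1).\qedhere
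\]
\end{proof}

\begin{lem}\label{lem:P}
\begin{enumerate}
\item If $G_1,\ldots,G_s$ are the indecomposable components of a foliation, then $(G_1,\ldots,G_s,0,\ldots,0)\in\calP$.
\item $\calP$ is invariant under adding a positive multiple of one entry to another.
\item For a pants decomposition $\gamma$, let $\mathcal A$ be the interior of the set of non-negative matrices $a$ such that $(\sum_la_{jl}\gamma_l)_j\in\calP$. Then every positive diagonal matrix is in the closure of $\mathcal A$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Theorem C]{LM}, the ergodic measures of a minimal foliation are simultaneous limits of pairwise disjoint weighted curves. Applying this to each minimal component gives (1).

For (2), we may assume that the first entry is added to the second. By Lemma~\ref{lem:orbit} and continuity, it suffices to treat the weightings of one pants decomposition, which we choose with $\gamma_1$ adjacent to $\gamma_2$. Replace $\gamma_1$ by a different curve $\delta_1$, and then $\gamma_2$ by a different curve $\delta_2$, keeping a pants decomposition at each step. The curve $\gamma_2$ lies on the boundary of the subsurface filled by $\gamma_1$ and $\delta_1$. Since $\delta_2$ crosses $\gamma_2$ but not $\delta_1$, it crosses $\gamma_1$. Apply $\tau_1^{\lfloor nt\rfloor}\tau_2^n$ and divide the first two entries by $n$. In the limit,
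\[
\big(t\,i(\delta_1,\gamma_1)\gamma_1,\ t\,i(\delta_2,\gamma_1)\gamma_1+i(\delta_2,\gamma_2)\gamma_2,\ \gamma_3,\ldots,\gamma_k\big)\in\calP
\]
for every $t>0$. Rescaling the entries proves (2).

For (3), let $w$ be a positive diagonal matrix and let $e_{jl}$ be the matrix units. The map $t\mapsto\big(\prod_{j,l}(1+t_{jl}e_{jl})\big)w$ is a local diffeomorphism at $t=0$. By (2), it sends small $t$ with positive entries into $\mathcal A$.
\end{proof}

A positive invertible $2\times2$ matrix is a product of permutation, positive diagonal and non-negative elementary matrices. Thus for $k=2$, the lemma shows that $\calP$ is the set of all disjoint pairs.

We also need a dual form of the theorem of Lenzhen and Masur.

\begin{lem}\label{lem:dualcurves}
Let $K_1,\ldots,K_s$ be the indecomposable components of a foliation $K$, where $K_1,\ldots,K_m$ are those that are not weighted curves. For every $\eps>0$, there are pairwise disjoint weighted curves $\alpha_1,\ldots,\alpha_m$, contained in the minimal components of $K$, such that $|i(\alpha_j,K_j)-1|\leq\eps$ and $i(\alpha_j,K_l)\leq\eps$ for $l\neq j$.
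\end{lem}
\begin{proof}
We may assume that $\eps$ is small. Write the transverse measure of $K$ as $\mu=\sum\mu_j$, where the $\mu_j$ are concentrated on pairwise disjoint Borel unions of leaves $E_j$. By the Lebesgue density theorem, there are disjoint transverse arcs $I_1,\ldots,I_m$ in the minimal components, all of the same measure $\nu$, with $\mu(I_j\setminus E_j)<\eps^2\nu$.

The first return map of the leaves to $I_j$ acts on $I_j\times\{\text{up},\text{down}\}$ and preserves $\mu$. Discard the following pairs $(x,\pm)$:
\begin{itemize}
\item those where $x\notin E_j$ or the leaf of $x$ is singular;
\item those where $x$ lies in a subarc $J\subset I_j$ with $\mu(J\setminus E_j)>\eps\mu(J)$;
\item among the others, those whose leaf meets some $I_l$, $l\neq j$, before it returns to $I_j$.
\end{itemize}
The second set has measure $O(\eps\nu)$ by the maximal inequality. The third is mapped injectively by holonomy into $\bigcup_{l\neq j}(I_l\cap E_j)\times\{\pm\}$, so it has measure $O(\eps^2\nu)$, as does the first. Hence some leaf has three consecutive crossings $x_0,x_1,x_2$ with $I_j$, none of which is discarded.

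If two consecutive crossings have the same direction, close up the leaf segment between them with the subarc $J$ of $I_j$ that joins them. Otherwise, one segment has both its ends $x_0,x_1$ on one side of $I_j$, and the next has both its ends $x_1,x_2$ on the other side. In that case, join the two upper ends to the two lower ends by disjoint arcs in a thin neighborhood of $I_j$, and let $J=[x_0,x_2]$.

In both cases, a small perturbation gives a simple closed curve transverse to $K$, whose $\mu_l$-measure is $\mu_l(J)$ for every $l$. Closed transversals realize intersection numbers \cite[Expos\'e 5]{FLP}, so this curve with weight $1/\mu(J)$ satisfies the required inequalities. For different $j$, the leaf segments lie in different sets $E_j$ and avoid each other's arcs, so the curves are disjoint.
\end{proof}

\section{Extremal length near noded surfaces}\label{sec:noded}

Fix a complete hyperbolic metric of finite area on $S$, and realize foliations as measured geodesic laminations. Give each curve $\eta$ a collar of half the standard width. A leaf that meets this collar either is $\eta$ or crosses the collar.

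The \emph{winding number} of a crossing arc is the signed length of its projection to $\eta$, divided by the length of $\eta$. Two geodesic arcs with winding numbers $\theta,\theta'$ cross $|\theta-\theta'|+O(1)$ times, so disjoint arcs have the same winding number up to $O(1)$. Let $\tw_\eta(F)$ be the integral of the winding number over the arcs of $F$ if $i(F,\eta)>0$, and the weight of $\eta$ in $F$ otherwise. Then the mass of the crossings between $F$ and $F'$ in the collar is
\begin{equation}\label{eq:collar}
\big|i(F,\eta)\tw_\eta(F')-i(F',\eta)\tw_\eta(F)\big|+O\big(i(F,\eta)\,i(F',\eta)\big),
\end{equation}
with a constant independent of $F$ and $F'$. Estimates of this kind appear in \cite{Minsky,MT}.

Let $\sigma$ be a multicurve. We say that $F_n$ converges to $F\in\MF(S\setminus\sigma)$ \emph{away from $\sigma$} if $i(F_n,\sigma)\to0$ and the part of $F_n$ outside the collars of $\sigma$ converges weakly to $F$, as a measure on the projectivized tangent bundle.

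\begin{lem}\label{lem:away}
If $i(F_n,\sigma)\to0$ and $i(F_n,\alpha)$ is bounded for each curve $\alpha$ in $S\setminus\sigma$, then a subsequence of $F_n$ converges away from $\sigma$. If $F_n\to F$ and $F_n'\to F'$ away from $\sigma$, then:
\begin{enumerate}
\item $i(F_n,\alpha)\to i(F,\alpha)$ for each curve $\alpha$ in $S\setminus\sigma$, and if this limit is zero, then $|\tw_\alpha(F_n)|$ tends to the weight of $\alpha$ in $F$;
\item the mass of the crossings between $F_n$ and $F_n'$ outside the collars of $\sigma$ has lower limit at least $i(F,F')$, and tends to $i(F,F')$ if $F$ and $F'$ have no common leaf;
\item if a curve $\beta$ crosses only one component $\sigma_j$ of $\sigma$, then $i(F_n,\beta)=i(\sigma_j,\beta)\,|\tw_{\sigma_j}(F_n)|+O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose finitely many curves that fill $S\setminus\sigma$. Leaf segments that avoid the collars and cross none of these curves have bounded length. Indeed, they would otherwise accumulate on a lamination in $S\setminus\sigma$ crossing none of the curves. Hence the length of $F_n$ outside the collars is bounded, and a subsequence converges weakly there. The mass of the leaves entering the collars tends to zero, so the limit is invariant under the geodesic flow. Its leaves do not cross, so it is a measured lamination.

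For (1), note that $i(F_n,\alpha)$ is the flux of $F_n$ through one boundary of the collar of $\alpha$, which leaves cross at angles bounded below. The length of $F_n$ in that collar, divided by the length of $\alpha$, is $|\tw_\alpha(F_n)|+O(i(F_n,\alpha))$. Both quantities pass to the limit.

For (2), crossings at angles bounded below pass to the limit. If the limits have disjoint supports in the projectivized tangent bundle, then crossings at small angles have mass tending to zero. Finally, (3) follows from \eqref{eq:collar} and the bound on the length outside the collars.
\end{proof}

Suppose now that $Y_n$ degenerates to $Y$. For $q\in Q(Y_n)$, let $\res_j(q)$ be the constant Fourier coefficient of $q/d\zeta^2$ on $C_j$. If $|q/d\zeta^2|\leq N$ on $\partial C_j$, then Cauchy's estimates and the maximum principle give
\begin{equation}\label{eq:fourier}
q/d\zeta^2=\res_j(q)+O\big(Ne^{-2\pi y}+Ne^{-2\pi(M_j-y)}\big),\qquad y=\im\zeta .
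\end{equation}
The next result is an asymptotically exact form of Minsky's estimate of extremal length up to bounded factors \cite[Theorem 5.1]{Minsky}. The case of a fixed multicurve on $Y$ is treated in \cite[Section 4]{FBR}, and the use of \eqref{eq:fourier} goes back to \cite{Masur}.

\begin{prop}\label{prop:noded}
Suppose that $Y_n$ degenerates to $Y$. Let $q_n\in Q(Y_n)$ have bounded norm and let $F_n=V(q_n)$. Along a subsequence, $q_n$ converges locally uniformly to some $q\in Q(Y)$, the numbers $M_j\res_j(q_n)$ converge to limits $\omega_j^2$, and
\begin{enumerate}
\item $\EL(F_n,Y_n)\to\EL(V(q),Y)+\sum_{j>r}|\omega_j|^2$;
\item $F_n\to V(q)$ away from $\sigma$;
\item $\sqrt{M_j}\,i(F_n,\sigma_j)\to|\re\omega_j|$ and $|\tw_{\sigma_j}(F_n)|/\sqrt{M_j}\to|\im\omega_j|$.
\end{enumerate}
\end{prop}
\begin{proof}
The bound on the norms makes $(q_n)$ a normal family with integrable limits, and \eqref{eq:fourier} holds with $N$ bounded. For fixed $T$, the area of the part $T\leq y\leq M_j-T$ of $C_j$ is $(M_j-2T)|\res_j(q_n)|+O(e^{-2\pi T})$. Thus $M_j\res_j(q_n)$ is bounded, and we can pass to a subsequence as in the statement. No area is lost at the punctures of $S$, where the poles are at most simple. Letting $n\to\infty$ and then $T\to\infty$ gives (1).

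We have $\EL(\sigma_j,Y_n)\leq1/M_j$, and $\EL(\alpha,Y_n)$ is bounded for each curve $\alpha$ on $Y$. By Minsky's inequality and Lemma~\ref{lem:away}, we may assume that $F_n\to F$ away from $\sigma$. We now work on one component of $Y$. Integrating $|\re\sqrt{q_n}|$ over representatives of $\alpha$ gives $i(F,\alpha)\leq i(V(q),\alpha)$. Hence $\EL(F,Y)\leq\|q\|$ by \eqref{eq:dual}.

If $\alpha$ is transverse to $V(q)$ and avoids its singularities, then it is transverse to $V(q_n)$ for large $n$, and therefore $i(F,\alpha)=i(V(q),\alpha)$. The foliation $H(q)$ is a limit of weighted multicurves of this kind. To see this, cut the flat surface into finitely many rectangles, which gives a train track that carries $H(q)$ and is transverse to $V(q)$, and approximate the weights by rational ones. It follows that $i(F,H(q))=\|q\|$. The case of equality in Minsky's inequality gives $F=V(q)$, which proves (2).

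For (3), we drop the index $j$. On the middle circle of $C$, we have $\sqrt{q_n}=\pm(\omega+o(1))\,d\zeta/\sqrt M$. Integrating gives $\sqrt M\,i(F_n,\sigma)\leq|\re\omega|+o(1)$. If $\re\omega\neq0$, then the circle is a transversal and equality holds. This proves the first limit.

Let $\beta$ be a curve that crosses this node $\kappa>0$ times and crosses no other node. It can be represented by fixed arcs outside the cylinders and $\kappa$ straight segments across $C$, of bounded horizontal displacement. The square root of the error in \eqref{eq:fourier} has bounded integral in $y$. Hence for every $\theta$,
\begin{equation}\label{eq:upper}
i\big(V(e^{2\I\theta}q_n),\beta\big)\leq\kappa\sqrt M\big(|\im(e^{\I\theta}\omega)|+o(1)\big).
\end{equation}
Every representative of $\beta$ crosses $C$ at least $\kappa$ times. For the same reason, the $q_n$-length $L_n$ of its homotopy class is therefore at least $\kappa\sqrt M(|\omega|-o(1))$. Sum the inequality $|\sin\theta|\,|h|\leq|\re h|+|\re(e^{\I\theta}h)|$ over the holonomy vectors $h$ of the segments of a flat geodesic representative, taken in the metric completion. This gives
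\[
|\sin\theta|\,L_n\leq i(F_n,\beta)+i\big(V(e^{2\I\theta}q_n),\beta\big).
\]
Choose $\theta$ so that $e^{\I\theta}\omega$ is real. The last term is then $o(\sqrt M)$ by \eqref{eq:upper}, and $|\sin\theta|\,|\omega|=|\im\omega|$. Together with \eqref{eq:upper} for $\theta=0$, this shows that $i(F_n,\beta)/\sqrt M\to\kappa|\im\omega|$. We conclude by Lemma~\ref{lem:away}(3).
\end{proof}

\section{A formula for all horofunctions}\label{sec:all}

We treat the two implications in Theorem~\ref{thm:all} separately.

\begin{prop}\label{prop:suff}
Every non-zero function of the form \eqref{eq:main} represents a point in the closure of the set of multitwist limits \eqref{eq:twistlimit}.
\end{prop}
\begin{proof}
Let $\mathcal C$ consist of $0$ and the squares of the representatives of points in that closure. It is closed under pointwise limits. Let $\gamma$ be a pants decomposition, let $X\in\Teich(S)$ and let $A\in\calP$. We claim that
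\begin{equation}\label{eq:step}
F\mapsto\EL\Big(\sum_ji(A_j,F)\gamma_j,\;X\Big)
\end{equation}
is in $\mathcal C$. If $A_j=w_jf(\gamma_j)$, this is the square of \eqref{eq:twistlimit} for $f(\gamma)$ and $f(X)$. The claim follows by Lemma~\ref{lem:orbit}.

Given $Y$, take any $\gamma$ with $\gamma_j=\sigma_j$ for $j>r$. In \eqref{eq:step}, let $X$ be obtained by plumbing $Y$ with all moduli equal to $n$, and replace $A_j$ by $\sqrt nA_j$ for $j>r$. For each $F$ the result is bounded in $n$, because $\EL^{1/2}$ is subadditive by \eqref{eq:dual}. By Proposition~\ref{prop:noded}, it converges to the right-hand side of \eqref{eq:main} with $K_j=\gamma_j$.

Weights on the $\gamma_j$ can be absorbed in the $A_j$. Finally, a general tuple $(K_j)$ is a limit of weighted pants decompositions of $Y$, by Lemma~\ref{lem:P}(1) applied to each component of $Y$.
\end{proof}

\begin{prop}\label{prop:nec}
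Every $\xi\in\hb$ has the form \eqref{eq:main}.
\end{prop}
\begin{proof}
Write $\xi=\lim\phi_n(Y_n)$, where $Y_n$ degenerates to $Y$, and let $d_n=d(o,\phi_n(Y_n))\to\infty$. For $F\in\MF(S)$, put $F_n=e^{-d_n}\phi_n^{-1}(F)$, so that $\EL(F_n,Y_n)\to\xi(F)^2$.

For each curve $\alpha$ on $Y$, the sequence $e^{-d_n}\phi_n(\alpha)$ is bounded in $\MF(S)$ by Kerckhoff's formula. After a diagonal extraction, it converges to some $L^*(\alpha)$ for every $\alpha$. By Proposition~\ref{prop:noded}, every subsequence of $F_n$ has a further subsequence that converges away from $\sigma$. The limit $L(F)$ is determined by
\begin{equation}\label{eq:adjoint}
i(L(F),\alpha)=i(F,L^*(\alpha)),
\end{equation}
so the whole sequence converges.

Since $i(F_n,F_n')=e^{-2d_n}i(F,F')\to0$, Lemma~\ref{lem:away}(2) shows that the foliations $L(F)$ are pairwise disjoint. Their indecomposable components therefore fall into $s\leq r$ projective classes $K_1,\ldots,K_s$, and we can write
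\[
L(F)=\sum_{j\leq s}f_j(F)K_j .
\]
We order the $K_j$ so that those with $m<j\leq s$ are the curves, taken with weight one.

\emph{Curves and nodes.} Let $\eta$ be one of these curves or a node. Along a subsequence, $\phi_n(\eta)$ divided by its hyperbolic length converges to some $B\neq0$. Fix $F^0$ with $i(B,F^0)=1$. Then $i(F^0,\phi_n(\eta))$ is bounded below for large $n$, and for every $F$ we have
\[
i(F_n,\eta)\to0\quad\text{and}\quad\frac{i(F_n,\eta)}{i(F^0_n,\eta)}\to i(B,F).
\]
Dividing \eqref{eq:collar} by $i(F_n^0,\eta)$ gives
\[
\Big|\tw_\eta(F_n)-\frac{i(F_n,\eta)}{i(F^0_n,\eta)}\tw_\eta(F^0_n)\Big|\leq\frac{e^{-d_n}\,i(F,F^0)}{i(F^0,\phi_n(\eta))}+O(i(F_n,\eta))\to0 .
\]
If $\eta=K_j$, then Lemma~\ref{lem:away}(1) yields $f_j(F)=i(A_j,F)$ with $A_j:=f_j(F^0)B$.

If $\eta=\sigma_j$, pass to a subsequence along which Proposition~\ref{prop:noded} applies to $F_n^0$, with limit $\omega_j^0$. Then for every $F$,
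\[
M_j\,i(F_n,\sigma_j)^2+\tw_{\sigma_j}(F_n)^2/M_j\to i(A_j,F)^2\quad\text{with }A_j:=|\omega^0_j|B.
\]
In both cases, $A_j$ is a limit of multiples of $\phi_n(\eta)$.

\emph{Minimal components.} Let $\alpha_1^\eps,\ldots,\alpha_m^\eps$ be the weighted curves on $Y$ given by Lemma~\ref{lem:dualcurves} for $K=\sum K_j$. By \eqref{eq:adjoint}, for every $F$,
\[
i(L^*(\alpha_j^\eps),F)=\sum_lf_l(F)\,i(K_l,\alpha_j^\eps)\to f_j(F)\quad\text{as }\eps\to0 .
\]
Thus $L^*(\alpha_j^\eps)$ converges to a foliation $A_j$ with $f_j=i(A_j,\cdot)$.

Set $A_j=0$ and $K_j=0$ for $s<j\leq r$. Proposition~\ref{prop:noded} now gives \eqref{eq:main}. For small $\eps$, the curves $\alpha_j^\eps$, the curves $K_{m+1},\ldots,K_s$ and the nodes are disjoint and distinct, so their images under $\phi_n$ are part of a pants decomposition. Letting $n\to\infty$ and then $\eps\to0$ shows that $(A_j)\in\calP$.
\end{proof}

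\begin{proof}[Proof of Theorem~\ref{thm:all}]
The two propositions give the formula and (2). For (1), the map $A\mapsto(\sum_ji(A_j,\cdot)^2)^{1/2}$ induces a continuous map from the compact space $(\calP\setminus\{0\})/\RR_{>0}$ to $\hb$. Its image contains $\mathcal B$ by \eqref{eq:walsh} and Lemma~\ref{lem:P}(1), hence contains $\Bclose$.

Conversely, if $V(q)$ is supported on a pants decomposition $\gamma$, then the coefficient of $i(\gamma_j,\cdot)^2$ in $\calE_q^2$ is the modulus of the $j$-th cylinder. The ratios of these moduli can be prescribed arbitrarily \cite{Strebel}. So the map sends weighted pants decompositions into $\mathcal B$, and its image lies in $\Bclose$.
\end{proof}

\section{Disjoint foliations that are not limits}\label{sec:notall}

In view of Lemma~\ref{lem:P}, one might expect $\calP$ to contain every $k$-tuple of pairwise disjoint foliations. This is not the case.

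\begin{prop}\label{prop:notall}
Let $k\geq23$ and let $\gamma$ be a pants decomposition. Let $a_{jl}=1$ if $l-j\in\{0,1,4,9,11\}$ modulo $k$, and $a_{jl}=0$ otherwise. Then $(\sum_la_{jl}\gamma_l)_j\notin\calP$.
\end{prop}
\begin{proof}
The bipartite graph $\Gamma$ with incidence matrix $a$ is connected and $5$-regular, and has no $4$-cycle. Suppose that weighted pants decompositions $(\delta_j^n)_j$ converge to the given tuple. For large $n$, at least five of their curves meet the collar of $\gamma_l$, so none of them is $\gamma_l$. Their arcs in that collar have the same winding number up to $O(1)$. By Lemma~\ref{lem:away}(1), there are thus positive multiples $\beta_l^n$ of $\gamma_l$ such that $i(\delta_j^n,\beta_l^n)\to a_{jl}$.

Two pants decompositions with no common curve fill $S$. Let $X_n(t)$ be the surface that carries a quadratic differential with vertical foliation $e^t\sum_j\delta_j^n$ and horizontal foliation $e^{-t}\sum_l\beta_l^n$. By \eqref{eq:pinch} and \eqref{eq:walsh}, the limits of $\sum_j\EL(e^t\delta_j^n,X_n(t))$ as $t\to+\infty$ and $t\to-\infty$ are close to $5k$ and $k$ respectively when $n$ is large. Choose $t_n$ at which this sum equals $3k$.

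After changing markings and passing to a subsequence, $X_n(t_n)$ degenerates to some $Y$. Call each component and each node of $Y$ a \emph{piece}. By a foliation on a node we mean a vector $v\in\RR^2$, with $i(v,v')=|\det(v,v')|$ and $\EL(v)=|v|^2$. The limit of a sequence $F_n$ on the node $\sigma_j$ is the limit of $(\sqrt{M_j}\,i(F_n,\sigma_j),\tw_{\sigma_j}(F_n)/\sqrt{M_j})$.

By Proposition~\ref{prop:noded}, we may assume that $e^{t_n}\delta_j^n$ and $e^{-t_n}\beta_l^n$ have limits $\delta_j$ and $\beta_l$ on the union of the pieces. On $Y$, the sums $\delta=\sum\delta_j$ and $\beta=\sum\beta_l$ are the two foliations of one quadratic differential. Using also \eqref{eq:collar} and Lemma~\ref{lem:away}(2), we get
\[
i(\delta_j,\beta_l)=a_{jl},\qquad\EL(\delta)=5k,\qquad\sum_j\EL(\delta_j)=3k .
\]
On a node, the $\delta_j$ are non-negative multiples of one vector, so we count the part of $\delta$ there as one indecomposable component, and likewise for $\beta$. Then $\delta$ has at most $k$ indecomposable components $V_e$, and $\beta$ has at most $k$ indecomposable components $H_e$.

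Expanding the $\delta_j$ in the $V_e$ writes $a$ as a sum of at most $k$ non-negative matrices of rank one. As $\Gamma$ has no $4$-cycle, each is supported in one row or one column. There are $5k$ entries to cover, so the supports are $k$ disjoint sets of five entries. As $\Gamma$ is connected, they are all rows or all columns. After relabelling, one of the following holds:
\begin{itemize}
\item[(V1)] $\delta_j=V_j$ for all $j$;
\item[(V2)] $V_l$ crosses only $\beta_l$, and $\delta_j=\frac15\sum_la_{jl}V_l$, for all $j,l$.
\end{itemize}
By symmetry, one of the following holds as well:
\begin{itemize}
\item[(H1)] $\beta_l=H_l$ for all $l$;
\item[(H2)] $H_j$ crosses only $\delta_j$, and $\beta_l=\frac15\sum_ja_{jl}H_j$, for all $j,l$.
\end{itemize}

Under (V2) and (H2), $V_l$ crosses some $H_j$, hence five of the $\beta$'s, which is a contradiction. Under (V1) and (H2), or (V2) and (H1), each $V_e$ crosses only $H_e$. The union of two laminations that fill a connected surface is connected, so the $V_e$ lie on different pieces. Then $\sum_j\EL(\delta_j)$ equals $\EL(\delta)=5k$ in the first case and $\EL(\delta)/5=k$ in the second, rather than $3k$.

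This leaves (V1) and (H1), so that $i(V_j,H_l)=a_{jl}$. All the $V_j$ lie on one piece because $\Gamma$ is connected, so $Y$ has no nodes. Their supports are distinct, because they cross different sets of $H_l$'s. Approximate each $V_j$ by a curve $\alpha_j$ in the subsurface or annulus that it fills. We obtain a pants decomposition with $i(\alpha_j,H_l)>0$ if and only if $a_{jl}=1$.

Five of the $H_l$ cross $\alpha_1$. Each has connected support and crosses other pants curves, so it crosses one of the at most four curves adjacent to $\alpha_1$. Two of them cross the same adjacent curve, which gives a $4$-cycle in $\Gamma$.
\end{proof}

\section{Upper bounds on dimension}\label{sec:upper}

We bound the dimension of the fibers of $\Pi$. Fix $q\in Q^1(o)$, let $G_1,\ldots,G_s$ be the indecomposable components of $V(q)$, and put $x_l(F)=i(G_l,F)$. The two inequalities in the next lemma are due to Azemar \cite{Azemar}.

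\begin{lem}\label{lem:fiber}
If $\xi\in\Pi^{-1}(q)$, then $i(V(q),\cdot)\leq\xi\leq\calE_q$. In any expression \eqref{eq:main} for $\xi$, each $A_j$ with $j>r$ or $K_j\neq0$ is a non-negative combination of the $G_l$.
\end{lem}
\begin{proof}
Let $X_n=R_{q_n}(t_n)\to\xi$, so that $q_n\to q$. For $t\leq t_n$, Minsky's inequality and Kerckhoff's formula give
\[
i(V(q_n),F)^2\leq e^{-2t_n}\EL(F,X_n)\leq e^{-2t}\EL(F,R_{q_n}(t)).
\]
Let $n\to\infty$ and then $t\to\infty$ to get the inequalities. They imply that $i(A_j,\cdot)\leq C\,i(V(q),\cdot)$ for some $C$. Thus $A_j$ is disjoint from $V(q)$, and by Lemma~\ref{lem:isolate} each of its components is proportional to some $G_l$.
\end{proof}

\begin{prop}\label{prop:upperB}
We have $\dim(\Bclose\cap\Pi^{-1}(q))\leq k(k-1)/2$.
\end{prop}
\begin{proof}
For $f\in\RR_{>0}^s$, let $q_f\in Q(o)$ have vertical foliation $\sum f_lG_l$, and let $h(f)=x(H(q_f))$. If $h(f)=h(f')$, then $i(V(q_f),H(q_{f'}))=\|q_f\|$, and similarly with $f$ and $f'$ exchanged. Minsky's inequality and its case of equality then give $f=f'$. By invariance of domain, the image of $x$ contains a neighborhood of $h:=h(1,\ldots,1)$.

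Let $\xi\in\Bclose\cap\Pi^{-1}(q)$. By Theorem~\ref{thm:all}(1) and Lemma~\ref{lem:fiber}, $\xi^2=x^TPx$ for a symmetric $s\times s$ matrix $P$, and
\[
\Big(\sum_lx_l\Big)^2\leq x^TPx\leq\sum_lx_l^2/h_l
\]
near $h$. Since $\sum h_l=1$, the two bounds agree to first order at $h$, so $Ph=(1,\ldots,1)$. This confines $P$ to an affine space of dimension $s(s-1)/2$.
\end{proof}

For the whole fiber, we use a quantitative form of the classical fact that disjoint foliations span an isotropic subspace for the Thurston symplectic form.

Let $\sigma$ have $k-r$ components. The space $\MF(S\setminus\sigma)$ is covered by the cones of weights of finitely many complete train tracks. Each cone spans a vector space of dimension $2r$, on which the Thurston form $\Omega$ is non-degenerate \cite[Chapter 3]{PH}. This form is a multiple of the algebraic intersection number in the orientation cover of the track, so $|\Omega(J,J')|\leq C\,i(J,J')$. Moreover, $i$ is Lipschitz in the weights on bounded sets \cite{LuoStong}.

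\begin{lem}\label{lem:cover}
Consider the $s$-tuples $(J_1,\ldots,J_s)$ of pairwise disjoint foliations whose sum lies in a given bounded subset of one of these cones. They can be covered by $O(\eps^{-r(s+4)})$ sets of diameter $\eps$.
\end{lem}
\begin{proof}
The $J_l$ are carried by the same track as their sum. Cover the bounded set by $O(\eps^{-4r})$ cells of diameter $\eps^2$, and let $Z$ be the set of entries of the tuples whose sum is in a given cell. If $J$ and $J'$ are two such sums, then
\[
i(J_l,J'_m)\leq i(J,J')=i(J,J')-i(J,J)=O(\eps^2).
\]
Hence $\Omega=O(\eps^2)$ on the convex hull $W$ of $Z\cup-Z$.

The restriction of $\Omega$ to an $(r+1)$-dimensional subspace is non-zero, and its norm is bounded below by compactness of the Grassmannian. So every $(r+1)$-dimensional ball in $W$ centered at $0$ has radius $O(\eps)$. By John's theorem, $W$ is comparable to an ellipsoid, and hence lies within $O(\eps)$ of an $r$-dimensional subspace. Thus $Z$ is covered by $O(\eps^{-r})$ sets of diameter $\eps$, and $Z^s$ by $O(\eps^{-rs})$.
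\end{proof}

\begin{prop}\label{prop:upperH}
We have $\dim\Pi^{-1}(q)\leq k^2+6k$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:fiber}, every $\xi\in\Pi^{-1}(q)$ can be written as
\[
\xi(F)^2=\EL\Big(\sum_lx_l(F)J_l,\;Y\Big)+\sum_{j>r}\Big(\sum_lb_{jl}x_l(F)\Big)^2,
\]
where $J_1,\ldots,J_s$ are pairwise disjoint foliations on $Y$ and $b_{jl}\geq0$. Measure the distance between functions by the supremum norm on $\{F:\EL(F,o)=1\}$. By \eqref{eq:dual} and Kerckhoff's formula, $\xi$ is a locally Lipschitz function of $(Y,J,b)$. By Lemma~\ref{lem:cover}, these parameters range over countably many sets of Hausdorff dimension at most
\[
2r+r(s+4)+(k-r)s\leq k^2+6k.\qedhere
\]
\end{proof}

\section{Balls of large dimension}\label{sec:lower}

Fix a pants decomposition $\gamma$, and write $E(X,x)=\EL(\sum_jx_j\gamma_j,X)$. For $x\in\RR_{>0}^k$, let $q(X,x)$ be the corresponding Jenkins--Strebel differential. Its cylinders have heights $x_j$ and circumferences $\ell_j=\ell_j(X,x)$. We will show that the functions $x\mapsto E(X,ax)$ depend on at least $k^2+k$ parameters as $X$ and the matrix $a$ vary.

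For each pair of pants, let $(u_1,u_2,u_3)$ be the coordinate functions on $\RR^k$ that correspond to its three ends, with $0$ for a puncture. The linear forms $u_1\pm u_2\pm u_3$ are non-zero because $k\geq2$. Their kernels cut $\RR_{>0}^k$ into open convex \emph{chambers}.

Suppose that $\ell$ is in a chamber $D$. Then $q(X,x)$ has simple zeros and a simple pole at each puncture, and its critical graph is determined by $D$. In period coordinates, these differentials are parametrized linearly by their circumferences, heights and twists, which range over $D\times\RR_{>0}^k\times\RR^k$. The map from these parameters to $(X,x)$ is real-analytic. It is a local diffeomorphism, because at such a differential a tangent vector to $Q(X)$ is determined by the variation of the real parts of the periods \cite{HM}. Hence
\[
\mathcal O_D=\{(X,x):\ell(X,x)\in D\}
\]
is a connected open set on which $E=\sum\ell_jx_j$ is real-analytic. The union of the sets $\mathcal O_D$ is dense in $\Teich(S)\times\RR_{>0}^k$, since circumferences can be perturbed.

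For $(X,x)\in\mathcal O_D$, let $W(X,x)$ be the span of the germs at $x$ of the functions
\[
y\mapsto y_j\frac{\partial E}{\partial y_l}(X,y)\quad(1\le j,l\le k),\qquad y\mapsto\partial_vE(X,y)\quad(v\in T_X\Teich(S)).
\]
We call $(X,x)$ \emph{regular} if $\dim W(X,x)\geq k^2+k$.

Minsky's inequality gives $E(X,y)E(X,x)\geq(\sum_l y_l\ell_l(X,x))^2$, with equality at $y=x$. Therefore $\partial E/\partial x_l=2\ell_l$. By Gardiner's formula \cite{Gardiner}, $\partial_vE$ is a fixed non-zero multiple of $\re\langle v,q(X,x)\rangle$, where the pairing is the duality between $T_X\Teich(S)$ and $Q(X)$. So $W(X,x)$ contains the functions $x_j\ell_l$ and all real-linear functions of $q(X,x)$.

We find regular points near the surface $Y$ whose nodes are all the $\gamma_j$. Let $Y_M$ be obtained by plumbing $Y$ with all moduli equal to $M$. Put $\psi(u)=u^2\log|u|$, with $\psi(0)=0$, and
\[
\Psi=\frac1{2\pi}\sum_{\text{pants}}\Big(\psi(u_1)+\psi(u_2)+\psi(u_3)-\frac14\sum_{\pm,\pm}\psi(u_1\pm u_2\pm u_3)\Big).
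\]

\begin{lem}\label{lem:asymp}
There is a map $\rho$, which differs from $\nabla\Psi$ by a linear map, with the following property. Let $x=M\lambda$, $q=q(Y_M,x)$ and $\ell=\ell(Y_M,x)$. As $M\to\infty$, uniformly for $\lambda$ in a compact subset of a chamber,
\[
\ell\to\lambda,\qquad\res_j(q)=-\ell_j^2+O(e^{-\pi M}),\qquad x=M\ell+\rho(\lambda)+o(1).
\]
\end{lem}
\begin{proof}
It suffices to argue along sequences for which $\lambda$ converges. The differential $q/M$ has vertical foliation $\sqrt M\sum\lambda_j\gamma_j$, and bounded norm since $\EL(\gamma_j,Y_M)\le 1/M$. Proposition~\ref{prop:noded}(3) gives $\res_j(q)\to-\lambda_j^2$.

The maximum $N$ of $|q/d\zeta^2|$ on the boundaries of the $C_j$ stays bounded. Otherwise, by the maximum principle and \eqref{eq:fourier}, a subsequence of $q/N$ would converge to a non-zero integrable differential on $Y$, and thrice-punctured spheres have none. So $q$ converges on each component of $Y$ to the unique differential with the limiting residues. If the punctures are at $0,1,\infty$ and $a,b,c$ are the corresponding values of $u_1,u_2,u_3$ at $\lambda$, then this limit is
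\[
q_\infty=\frac{P(z)\,dz^2}{4\pi^2z^2(1-z)^2},\qquad P(z)=a^2(1-z)+b^2z-c^2z(1-z).
\]

By \eqref{eq:fourier}, a point $p_j$ on the middle circle of $C_j$ lies on a closed $q$-geodesic homotopic to $\gamma_j$. This geodesic must be a leaf of the $j$-th cylinder. Integrating $\sqrt q$ over the middle circle gives $\res_j(q)=-\ell_j^2+O(e^{-\pi M})$, and hence $\ell\to\lambda$.

The leaves through the points $p_j$ cut $Y_M$ into pairs of pants, each made of one component of the critical graph with cylinders attached. In such a pair of pants, the distance from a point $z$ to the critical graph is $|\re\int_{z_0}^z\sqrt q|$, for any singularity $z_0$ and any path. The height $x_j$ is the sum of the two such distances from $p_j$.

Suppose that $a>0$, and let $z_0$ be a root of $P$. As $z\to0$,
\begin{multline}\label{eq:radius}
2\pi\Big|\re\int_{z_0}^z\sqrt{q_\infty}\Big|=-a\log|z|+2a\log(2a)\\-\frac12\sum_{\pm,\pm}(a\pm b\pm c)\log|a\pm b\pm c|+o(1).
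\end{multline}
This is the classical formula for the conformal radii of three extremal non-overlapping domains \cite{Kolbina}. To check it, let $\Lambda(t,T)=\frac t2\log\frac{T+2t\sqrt P}{T-2t\sqrt P}$, and note that
\[
\Lambda\big(b,\,2b^2-P'(1)(1-z)\big)-\Lambda\big(a,\,2a^2+P'(0)z\big)-\Lambda\big(c,\,P'(z)\big)
\]
is a primitive of $\sqrt P/(z(1-z))$ whose real part vanishes at $z_0$.

By \eqref{eq:fourier}, $\sqrt q-\sqrt{\res_j(q)}\,d\zeta$ decays exponentially into $C_j$, uniformly in $M$. By dominated convergence, the distance from $p_j$ to the critical graph on the side of this puncture is therefore $M\ell_j/2$, plus $1/2\pi$ times the constant term of \eqref{eq:radius}, plus a fixed multiple of $a$ that accounts for the plumbing coordinate, plus $o(1)$. Adding the contributions of the two sides gives $M\ell_j+\partial_j\Psi(\lambda)+o(1)$, up to a linear function of $\lambda$.
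\end{proof}

\begin{prop}\label{prop:regular}
Regular points are dense in $\Teich(S)\times\RR_{>0}^k$.
\end{prop}
\begin{proof}
Regularity means that some minor in a matrix of Taylor coefficients is non-zero, and these coefficients are analytic on $\mathcal O_D$. It thus suffices to find one regular point in each $\mathcal O_D$.

Let $\Delta\subset D$ be a closed ball. For large $M$, Lemma~\ref{lem:asymp} shows that $\{Y_M\}\times M\Delta\subset\mathcal O_D$. It also gives the following uniform limits of functions of $\lambda\in\Delta$, where $l<j$:
\begin{align*}
-\re\res_j(q)&\to\lambda_j^2,& x_j\ell_j+M\re\res_j(q)&\to\lambda_j\rho_j,\\
x_j\ell_l/M&\to\lambda_j\lambda_l,& x_j\ell_l-x_l\ell_j&\to\lambda_l\rho_j-\lambda_j\rho_l.
\end{align*}
We claim that these $k^2+k$ limits are linearly independent on $\Delta$. The functions on the left are then independent for large $M$. So are their germs, by analyticity, and this yields a regular point.

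To prove the claim, it is enough to show that a matrix $B$ vanishes if $\lambda^TB\nabla\Psi(\lambda)$ is a polynomial on $\Delta$. Up to a polynomial, $\Psi=\sum_u\kappa_u\psi(u)$, where the sum is over pairwise non-proportional linear forms. Viewing each form also as a vector, we find that
\[
\sum_u\kappa_u\,(\lambda^TBu)\,u(\lambda)\log|u(\lambda)|
\]
is a polynomial on $\Delta$. Analytic continuation in $\mathbb C^k$ around the hyperplane $u=0$ shows that $Bu=0$ whenever $\kappa_u\neq0$.

The forms $u_1\pm u_2\pm u_3$ that involve at least two different variables occur in $\Psi$ only with negative coefficients, so they are all in the kernel of $B$. For a pair of pants bounded by at least two different curves, these forms span the coordinates of its boundary curves. Since $k\geq2$, every $\gamma_j$ bounds such a pair of pants. Hence $B=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
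The sphere $Q^1(o)$ has dimension $2k-1$. The two upper bounds follow from Hurewicz's theorem applied to $\Pi$, together with Propositions~\ref{prop:upperB} and~\ref{prop:upperH}.

For a pants decomposition $\gamma$, put $x(F)=(i(\gamma_j,F))_j$. This map takes every value in $\RR_{\geq0}^k$ \cite[Expos\'e 6]{FLP}. Let $\mathcal A$ be the non-empty open set of matrices from Lemma~\ref{lem:P}(3). By Theorem~\ref{thm:all}(1), the function $F\mapsto|a\,x(F)|$ represents a point of $\Bclose$ for every $a\in\mathcal A$. The map $a\mapsto a^Ta$ is a submersion to the symmetric matrices wherever $a$ is invertible. So the set of representatives of points of $\Bclose$, which is homeomorphic to $\Bclose\times\RR$, contains a ball of dimension $k(k+1)/2$. This gives the lower bound for $\dim\Bclose$.

Now let $U\subset\hb$ be open and non-empty. Write $\xi_{X,a}(F)=E(X,a\,x(F))^{1/2}$, which represents a point of $\hb$ for every $a\in\mathcal A$ by \eqref{eq:step}. By Theorem~\ref{thm:all}(2), we can choose $\gamma$ so that $U$ contains the point represented by some $\xi_{X_0,w}$, with $w$ a positive diagonal matrix. By Proposition~\ref{prop:regular}, there is a regular point $(X_1,y)$ with $X_1$ arbitrarily close to $X_0$. By Lemma~\ref{lem:P}(3), there is then an $a_1\in\mathcal A$, arbitrarily close to $w$, such that $a_1^{-1}y$ has positive entries. For close enough choices, $\xi_{X,a}$ represents a point of $U$ for all $(X,a)$ near $(X_1,a_1)$.

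Consider the derivatives of $E(X,ax)$ with respect to $X$ and $a$ at $(X_1,a_1)$, as functions of $x$ near $a_1^{-1}y$. After the change of variables $x\mapsto a_1x$, they span $W(X_1,y)$. Hence there are finitely many points $x^1,\ldots,x^N$ near $a_1^{-1}y$ such that the smooth map
\[
(X,a)\mapsto\big(E(X,ax^1),\ldots,E(X,ax^N)\big)
\]
has rank at least $k^2+k$ at $(X_1,a_1)$. This map is injective on some closed ball of dimension $k^2+k$ through that point. Therefore $(X,a)\mapsto\xi_{X,a}$ embeds this ball in the set of representatives of points of $U$, which is homeomorphic to $U\times\RR$. We conclude that $\dim U\geq k^2+k-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
An open subset of the compactification that is a manifold with boundary has dimension $2k$, since $\Teich(S)$ is open and dense. By Theorem~\ref{thm:dim}, every neighborhood of a point of $\hb$ has dimension at least $k^2+k-1>2k$.
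\end{proof}

\end{document}
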